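# Continuous phase transition and exact critical exponents in a 1d random field Ising model with long range interaction

Claude

*Autonomous unpublished manuscript*

*AMS Subject Classification:* 60K35, 82B27, 82B44. *Key words:* random field, long range interaction, critical exponents.

**Abstract.** We consider the Ising chain with couplings $n^{-2+\alpha}$, $\frac12<\alpha<1$, in a Gaussian random field whose covariance decays as $n^{-2\zeta}$. For every such $\alpha$, and for $\zeta$ slightly above the Imry–Ma threshold $1-\alpha$, we prove that the low temperature transition driven by the disorder is continuous. We also determine, up to multiplicative constants, the critical isotherm and the spatial sums of the connected and disconnected critical correlations. The isotherm has the non-classical exponent $\delta=\zeta/(\zeta-1+\alpha)$. For independent Gaussian fields we show that any jump of the magnetization is confined to values which tend to zero as $\alpha\downarrow\frac12$.

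## 1 Introduction

Dyson [Dy] showed that the Ising chain with ferromagnetic couplings $J(n)=n^{-2+\alpha}$, $0<\alpha<1$, is ordered at low temperature. For $\alpha>\frac12$ its critical point is of mean field type, and the critical isotherm has exponent $\delta=3$ [AF].

The effect of a weak random field is predicted by the argument of Imry & Ma [IM]. Reversing $L$ consecutive spins costs an energy $L^\alpha$. If the average of the field over $L$ sites has size $L^{-\zeta}$, the possible gain is $L^{1-\zeta}$, so order should survive when $\zeta>1-\alpha$. For independent fields $\zeta=\frac12$, and the prediction has been confirmed. Aizenman & Wehr [AW] proved uniqueness for $\alpha\le\frac12$. Cassandro, Orlandi & Picco [COP] proved order for $\frac12<\alpha<\frac{\ln3}{\ln2}-1$ and large $J(1)$. Ding, Huang & Maia [DHM] extended this to all $\alpha\in(\frac12,1)$ with no condition on $J(1)$. For higher dimensions see [BK], [DZ], [ABM].

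These existence proofs work deep inside the ordered phase. They do not describe how order is lost when the disorder grows. Even continuity cannot follow from general principles, since the mean field model with a two-valued field has a first order transition [Ah].

Physicists have studied the question at length. Bray [Br] gave a scaling theory for models with power law couplings and power law field correlations; see also [BTTS], [DD]. The chain with independent fields has been studied numerically in [LP], [DH], and by the functional renormalization group in [BTT]. To our knowledge, non-classical exponents have not been established rigorously for the disorder driven transition of any translation invariant random field Ising model.

In this paper we establish them when the field covariance decays as $n^{-2\zeta}$ and $\zeta$ is slightly larger than $1-\alpha$. This regime is the analogue of a dimension slightly above the lower critical one. We show that the spontaneous magnetization is continuous, and that at every point of the phase boundary three exponents take the values given by the scaling theory.

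The proof uses no contours. We switch on the couplings in order of increasing range, and the quenched pressure then satisfies a Hamilton–Jacobi equation with a variance as source term. A comparison argument controls this equation through infinitely many scales, although the magnetization may tend to zero. The errors made at one scale are damped at the next, because the random field smooths the isotherm.

Several ideas come from elsewhere. Hamilton–Jacobi equations for mean field pressures go back to [BZ], and the use of convexity at contact points is explained in [DM]. A cut-off on the range serves as flow parameter in Hutchcroft's work on long range percolation [Hu]. Playing Gaussian shifts against a boundary energy is the method of [AW], [AP]. Our upper bound on the critical susceptibility is a version of the inequality of Schwartz & Soffer [SS].

Two questions remain open. We do not show that there is only one critical disorder strength at each temperature. For independent fields, we bound the possible jumps of the magnetization but do not exclude them: our estimates are then sharp only while the magnetization stays bounded away from zero.

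## 2 Model, notations and main results

### 2.1 The model and the main results

Let $\alpha\in(\frac12,1)$, $\gamma=1-\alpha$, and $J(n)=n^{-1-\gamma}$ for $n\ge1$. The formal Hamiltonian on $\{-1,1\}^{\mathbb Z}$ is
$$-\sum_{x<y}J(y-x)\sigma_x\sigma_y-\sum_x(h_x+H)\sigma_x .$$
Here $H\in\mathbb R$, and $h$ is a centered Gaussian field with $\mathbb E\,h_xh_y=\theta^2\Gamma(x-y)$. We consider two cases.

- **(C)** Correlated fields: $\Gamma(n)=(1+|n|)^{-2\zeta}$, with $\gamma<\zeta<\frac12$.
- **(I)** Independent fields: $\Gamma(n)=\mathbf 1_{n=0}$, and we put $\zeta=\frac12$.

Let $\langle\cdot\rangle^+_H$ be the plus state at temperature $T=1/\beta$, and set
$$m(H)=\mathbb E\langle\sigma_0\rangle_H^+,\qquad m^*=m(0).$$
By standard consequences of the FKG inequalities (see [AW], [Bo]), $m$ is the right derivative of the quenched pressure. At $H=0$ the Gibbs state is almost surely unique if $m^*=0$, and almost surely not unique otherwise.

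We work in the region
$$\mathcal D=\{(T,\theta):\ \theta>0,\ 0<T\le\min(1,\theta^2)\}.$$
A *critical point* is a boundary point, relative to $\mathcal D$, of the set $\{m^*>0\}$. For a function $f$ on the sites and an interval $I$, we write $\bar f_I$ for the average of $f$ over $I$, and $\bar f_r$ when only the length $r=|I|$ matters. The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

**Theorem 2.1.** *Let $\alpha\in(\frac12,1)$. There is $\zeta_0\in(\gamma,\frac12)$ such that the following holds in case (C) for $\gamma<\zeta\le\zeta_0$.*

*(a) The function $m^*$ is continuous on $\mathcal D$. There are $0<\theta_1<\theta_2$ such that $m^*>0$ for $\theta\le\theta_1$ and $m^*=0$ for $\theta\ge\theta_2$.*

*(b) At every critical point, the Gibbs state $\langle\cdot\rangle$ at $H=0$ is almost surely unique, and*
$$m(H)\asymp H^{1/\delta}\quad(0<H\le1),\qquad\delta=\frac{\zeta}{\zeta-\gamma}.\tag{2.1}$$
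*Moreover, as $L\to\infty$,*
$$\mathbb E\big[\langle\bar\sigma_L\rangle^2\big]\asymp\mathbb E\langle\bar\sigma_L^2\rangle\asymp L^{-2(\zeta-\gamma)},\qquad\sum_{|x|\le L}\mathbb E\langle\sigma_0;\sigma_x\rangle\asymp L^{\gamma}.\tag{2.2}$$

**Remark.** By (a), for each small $T$ the half line $\theta\ge\sqrt T$ contains a critical point. The exponent $\delta$ diverges as $\zeta\downarrow\gamma$, whereas the same couplings without disorder give $\delta=3$.

**Theorem 2.2.** *For every $m_0\in(0,1)$ there is $\alpha_0>\frac12$ such that, in case (I) with $\frac12<\alpha\le\alpha_0$, the function $\max(m^*,m_0)$ is continuous on $\mathcal D$.*

Section 3 reduces the theorems to two propositions. The first is proved in Section 4. Section 5 contains the probabilistic estimates, the proof of the second proposition, and the proof of (2.2).

### 2.2 Switching on the interaction scale by scale

**Conventions.** Put $\kappa=\zeta/\gamma-1>0$, so that $1/\delta=\kappa/(1+\kappa)$. We treat the two cases together.

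- In case (C), set $m_0=0$ and $\lambda=\min(10^{-4},\frac14-\frac\gamma2)$. Constants $c,C,\dots$ depend only on $\alpha$.
- In case (I), set $\lambda=10^{-4}$. Constants depend only on $m_0$.

In particular, constants do not depend on $\kappa$, $T$ or $\theta$ unless we say so. We always assume $(T,\theta)\in\mathcal D$ and $\kappa\le\lambda/2$. In case (C) this gives $1-2\zeta\ge2\lambda$.

Summation by parts gives
$$J(n)=\sum_{r\ge2}a_r\frac{(r-n)_+}{r^2},\qquad a_r=r^2\big[J(r-1)-2J(r)+J(r+1)\big]\asymp r^{-1-\gamma}.$$
Let $\bar t=\sum_ra_r$, which is at least $1$. For $0<t\le\bar t$ let $\ell(t)$ be the least $r\ge1$ with $\sum_{r'>r}a_{r'}\le t$. The set $\{\ell=r\}$ has length $a_r$, and
$$\ell(t)\asymp t^{-1/\gamma},\qquad\ell(t)^{-\zeta}\asymp t^{1+\kappa}.$$

We do the estimates on the circle $\mathbb Z/N\mathbb Z$, with $N$ even. There $|x-y|$ is the distance on the circle, and all arcs have length at most $N/2$. The number of arcs of length $r$ containing $x$ and $y$ is $(r-|x-y|)_+$, so this function is positive definite. Since $\Gamma$ is nonnegative, nonincreasing and convex on $\{0,\dots,N/2\}$, it is a nonnegative combination of such functions and a constant. We may therefore give $h$ the covariance $\theta^2\Gamma(|x-y|)$ on the circle.

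For $0\le t\le\bar t$ define
$$U_t(\sigma)=\frac12\int_t^{\bar t}\sum_{|I|=\ell(u)}\bar\sigma_I^2\,du=\frac12\sum_{x,y}J_t(x,y)\sigma_x\sigma_y ,$$
omitting those $u$ with $\ell(u)>N/2$. Thus $t$ is the total strength of the couplings not yet switched on.

For a deterministic field $g=(g_x)$, let $\langle\cdot\rangle_{t,g}$ be the Gibbs measure with weight $\exp\beta\big(U_t+\sum_x(h_x+g_x)\sigma_x\big)$. By FKG it increases stochastically with $g$, and $\langle\sigma_x;\sigma_y\rangle\ge0$. For $g\equiv H$, let $Z$ be the partition function, and set
$$P_N(t,H)=\frac TN\,\mathbb E\ln Z,\qquad m_N=\partial_HP_N .$$
The function $P_N$ is even and convex in $H$. When $\ell(t)\le N/2$,
$$-\partial_t^+P_N(t,H)=\tfrac12\,\mathbb E\langle\bar\sigma_{\ell(t)}^2\rangle_{t,H},\tag{2.3}$$
and otherwise this derivative vanishes.

Cutting the circle into long arcs shows, as usual, that $P_N$ converges uniformly on $[0,\bar t]\times\mathbb R$ to a function $P$. Let $m(t,H)$ be the right derivative of $P$ in $H$. Then $m(0,H)=m(H)$, and by convexity
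$$\limsup_Nm_N(t,H)\le m(t,H)\le\liminf_Nm_N(t,H')\qquad\text{for }H'>H.\tag{2.4}$$

**Definition 2.3.** A function $f$ is *$(M,H_0)$-bounded* if $f(H)\le M\max(1,H/H_0)^\lambda$ for all $H\ge0$.

Suppose $m(t,\cdot)$ is $(M,H_0)$-bounded for all $t$ in some set. Taking the difference quotient over $[H,2H]$ shows that, for large $N$, $m_N(t,\cdot)$ is $(3M,H_0)$-bounded for the same $t$. We use this fact and (2.4) freely.

## 3 Proof of Theorems 2.1 and 2.2

Put $b=1/200$ and $\Theta(H)=(\theta H^\kappa)^{1/(1+\kappa)}$.

Suppose the magnetization at time $\tau$ is $M$. The remaining couplings then exert a mean field $\tau M$, while the random field averaged over $\ell(\tau)$ sites has size $\theta\tau^{1+\kappa}$. The ratio of the two is
$$w=\theta\tau^\kappa/M .$$

**Definition 3.1.** A pair $(\tau,M)\in(0,\bar t]\times(0,1]$ is *good* if:

- **(G1)** $m(t,\cdot)$ is $(3M,\tau M)$-bounded for every $t\in[0,\tau]$;
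- **(G2)** $|m(\tau,H)-M|\le w^3M$ whenever $w^b\le H/(\tau M)\le w^{-b}$.

**Proposition 3.2 (renormalization step).** *There is a constant $w_+\in(0,\frac1{10})$ with the following property. If $(\tau,M)$ is good, $w\le w_+$ and $3M\ge m_0$, then the pair*
$$\tau'=w^{15/8+6b}\,\tau,\qquad M'=m(\tau,\tau M)$$
*is good. Moreover*
$$\big|m(\tfrac12w^{-b}\tau M)-M\big|\le w^{b/2}M.\tag{3.1}$$

**Proposition 3.3 (no return).** *For each $w_1\in(0,1]$ there is $\kappa_1(w_1)>0$ such that the following holds for $\kappa\le\kappa_1(w_1)$. Suppose that $m$ is $(M,H_0)$-bounded, $H_0\le\bar tM$, and $\theta H_0^\kappa M^{-1-\kappa}\in[w_1,1]$. Then*
$$m(H)\le\max\big(m_0,\,2\Theta(H)/w_1\big)\qquad\text{for }0<H\le H_0 .$$

The pair $(\bar t,1)$ is good when $\theta$ is small. Indeed (G1) is trivial. Also $m(\bar t,H)=\mathbb E\tanh\beta(H+h_0)$, so (G2) follows from $T\le\theta^2$ and the Gaussian tail. We decrease $w_+$ so that this pair is good whenever $w_0:=\theta\bar t^\kappa\le w_+$.

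From now on we assume $\kappa\le\min(\lambda/2,\,w_+,\,\kappa_1(w_+/9))$. This condition defines $\zeta_0$ and $\alpha_0$.

**Proposition 3.4.** *Let $\hat m=\max(m^*,m_0)$ and $0<H\le\bar t$. There is $C_\kappa$, independent of $T$ and $\theta$, such that:*

1. *$m(H)\le\hat m+C_\kappa\big(\Theta(H)+\Theta(H)^{b/4}\big)$;*
2. *if $\hat m=0$, then $m(H)\le C_\kappa\Theta(H)$;*
3. *if $m^*>m_0$, then $m(H)\ge\Theta(H)/3$.*

*Furthermore, $\hat m\ge1-w_0^2$ if $w_0<\kappa$, and $m^*\le m_0$ if $w_0>w_+$.*

**Proof.** If $w_0>w_+$, apply Proposition 3.3 with $M=w_0/w_+>1$ and $H_0=\bar tM$. This gives $m(H)\le\max(m_0,C\Theta(H))$, and all the claims follow.

Otherwise, iterate Proposition 3.2 starting from $(\bar t,1)$. We obtain good pairs $(\tau_k,M_k)$ with parameters $w_k$. Stop at the first index $n\le\infty$ for which $w_n>w_+$ or $3M_n<m_0$. Write $H_k=\tau_kM_k$. For $k<n$,
$$|M_{k+1}/M_k-1|\le w_k^3,\qquad w_k^2\le H_{k+1}/H_k\le w_k,\qquad\Theta(H_k)^{1+\kappa}=w_kM_k^{1+\kappa}.\tag{3.2}$$

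Suppose $n<\infty$. Then $m$ is $(3M_n,H_n)$-bounded. Either $3M_n<m_0$, or $w_+<w_n\le2w_+$ and Proposition 3.3 applies with $w_1=w_+/9$. In both cases
$$m(H)\le\max(m_0,C\Theta(H))\quad\text{for }H\le H_n,\qquad\text{and so }m^*\le m_0.\tag{3.3}$$

Suppose $n=\infty$. For fixed $H>0$ and large $j$ we have $m(\tau_j,H)\ge m(\tau_j,H_j)=M_{j+1}$. Since $P(\tau_j,\cdot)\to P(0,\cdot)$, it follows that
$$m^*\ge\limsup_jM_j.\tag{3.4}$$

Now let $k<n$ and $H_{k+1}<H\le H_k$. By (3.1) and (3.2),
$$m(H)\le(1+w_k^{b/2})M_k,\qquad\Theta(H)\ge w_k^2M_k .$$
If $w_k\ge\kappa$, this gives $m(H)\le2\kappa^{-2}\Theta(H)$.

If $w_k<\kappa$, then $w_{k+1}\le w_k^{1+\kappa}/(1-w_k^3)\le e^{-\kappa}w_k$, and the same holds at all later steps. Hence $\sum_{j\ge k}w_j^3\le w_k^3/\kappa\le w_k^2$, and $M_j\ge(1-w_k^2)M_k$ for all $j\ge k$. The iteration can now stop only because $3M_n<m_0$. Using (3.4) if it does not stop, we get
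$$\hat m\ge(1-w_k^2)M_k>0 .$$
Therefore $m(H)-\hat m\le2w_k^{b/2}M_k\le2\Theta(H)^{b/4}$. Together with (3.3), this proves 1 and 2. The case $k=0$ gives the lower bound on $\hat m$.

If $m^*>m_0$, then $n=\infty$ by (3.3). The numbers $\tilde H_k=\frac12w_k^{-b}H_k$ tend to $0$, because $w_k\ge\theta\tau_k^\kappa$, and $\tilde H_0\ge\bar t$. Choose $k$ with $\tilde H_{k+1}<H\le\tilde H_k$. By (3.1), $m(H)\ge M_{k+1}/2\ge M_k/3$. By (3.2), $\Theta(H)^{1+\kappa}\le w_k^{1-b\kappa}M_k^{1+\kappa}\le M_k^{1+\kappa}$. This proves 3. ∎

**Proof of Theorem 2.2, Theorem 2.1(a) and (2.1).** The quotient $Q_H=[P(0,H)-P(0,0)]/H$ is continuous in $(T,\theta)$, and $m^*\le Q_H\le m(H)$. By item 1, $\max(Q_H,m_0)$ converges to $\hat m$ as $H\downarrow0$, locally uniformly on $\mathcal D$. Hence $\hat m$ is continuous. The last sentence of Proposition 3.4 provides $\theta_1$ and $\theta_2$.

In case (C), continuity gives $m^*=0$ at a critical point. Uniqueness follows, and item 2 is the upper bound in (2.1). A critical point is also a limit of points where item 3 applies. As an infimum of continuous difference quotients, $m(H)$ is upper semicontinuous in $(T,\theta)$. The lower bound in item 3 therefore passes to the limit. ∎

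## 4 The renormalization step

We need two lemmas, both proved in Section 5. Put $\nu_r=\theta r^{-\zeta}$.

Given fields $g^1\le g^2$, a *monotone coupling* is a coupling $\sigma^1\le\sigma^2$ of the two Gibbs measures, depending measurably on $h$. We write $\Delta=\sigma^2-\sigma^1$, and $\mathbf E$ for the average over both the coupling and $h$.

**Lemma 4.1.** *Suppose $m_N(t,\cdot)$ is $(M,H_0)$-bounded and $M\ge m_0$. Let $I$ be an arc of length $r$, and put $\Lambda_r=\max(1,\nu_r/H_0)^{2\lambda}$.*

*(a) If $|g|\le H_0$, then $\mathbb E\langle\bar\sigma_I^2\rangle_{t,g}\le CM^2\Lambda_r$.*

*(b) If $-H_0\le g^1\le g^2\le H_0$, every monotone coupling satisfies*
$$\mathbf E\bar\Delta_I^2\le CM^2\Lambda_r\,(\mathbf E\bar\Delta_I/M)^{1-\lambda}.$$

*(c) Let $0<\eta\le\bar t$ and $|H|+2\eta\le H_0$. Put $S=m_N(t,H+2\eta)-m_N(t,H-2\eta)$. Then*
$$\mathbb E\big\langle(\bar\sigma_I-m_N(t,H))^2\big\rangle_{t,H}\le2S^2+C(\nu_r/\eta)^2M^2\Lambda_r\,(S/M)^{1-\lambda}.$$

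Let $(\tau,M)$ satisfy the assumptions of Proposition 3.2. For the rest of this section we measure $t$ in units of $\tau$, spins and magnetizations in units of $M$, fields in units of $\tau M$, and pressures in units of $\tau M^2$. Equation (2.3) and the inequalities of Lemma 4.1 keep their form, and $\nu_{\ell(t)}\asymp wt^{1+\kappa}$. Set
$$A=w^{-b},\qquad s=w^3,\qquad\omega=w^{15/8},\qquad t_*=\omega w^{6b},\qquad\mu=m(1,1).$$
The new pair is $(t_*,\mu)$. We have $|\mu-1|\le s$ and $w^2\le t_*\le w^{3/2}$. All the inequalities below hold once $w_+$ is small enough.

**Lemma 4.2 (smoothing).** $\;m(1,1+\omega)-m(1,1-\omega)\le w^{1/9}s$.

**Proof of Proposition 3.2.**

*Step 1: (3.1) and (G1).* For $t\le1$ and large $N$, $m_N(t,\cdot)$ is $(9A^\lambda,A)$-bounded. By Lemma 4.1(a) and (2.3),
$$0\le-\partial_t^+P_N(t,H)\le CA^{2\lambda}\qquad\text{for }t<1,\ |H|\le A.\tag{4.1}$$
Compare the difference quotients of $P(t,\cdot)$ and $P(1,\cdot)$ on $[A/4,A/2]$ and on $[A/2,A]$. With (G2) this gives
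$$|m(t,A/2)-1|\le s+CA^{2\lambda-1}\le w^{b/2}\qquad\text{for all }t\le1 .$$
The case $t=0$ is (3.1). For $H\le1$ we get $m(t,H)\le3\mu$. For $H\ge1$ we have $m(t,H)\le3H^\lambda\le3\mu(H/\mu t_*)^\lambda$. So the new pair satisfies (G1).

*Step 2: a lower bound on the pressure.* Put
$$\Pi(t,H)=P(1,1)+\mu(H-1)+\tfrac12\mu^2(1-t),\qquad v=P-\Pi,\qquad v_N=P_N-\Pi .$$
Insert $\bar\sigma_I^2\ge2\mu\bar\sigma_I-\mu^2$ in $U_t-U_1$, and then use the convexity of $P(1,\cdot)$. This gives
$$P(t,H)\ge P\big(1,H+\mu(1-t)\big)-\tfrac12\mu^2(1-t)\ge\Pi(t,H).$$
Thus $v\ge0$.

*Step 3: a barrier.* Let $\rho=\rho(t)=t^{1+b}/A$ and $y=H-1+\mu(1-t)$. Define $\Psi=\Psi_1+\Psi_2+\Psi_3+\Psi_4$, where
$$\Psi_1=2\rho\,e^{-H/\rho},\qquad\Psi_2=3s\big(\sqrt{y^2+\omega^2}-\omega\big),$$
$$\Psi_3=e^{-A/4+\sqrt A(1-t)}\cosh H,\qquad\Psi_4=2w^{1/9}s\omega+w^{2-8b}s(1-t).$$
The function $\Psi$ is smooth and convex in $H$. We claim that, for large $N$,
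$$v_N<\Psi\qquad\text{on }[t_*,1]\times[-A/2,A/2].\tag{4.2}$$

For $H>0$ we have
$$\Psi(t,-H)-\Psi(t,H)\ge(4-6s)H>2\mu H=v_N(t,-H)-v_N(t,H).$$
So $v_N-\Psi$ is strictly larger at $H$ than at $-H$.

Consider $t=1$. On $[1/A,A]$, (G2) and Lemma 4.2 give
$$v\le w^{1/9}s\omega+2s(|y|-\omega)_+\le w^{1/9}s\omega+\Psi_2 .$$
On $[0,1/A]$, since $m\ge0$, we must add at most $\mu(1/A-H)\le\Psi_1$. Hence (4.2) holds at $t=1$ for large $N$. These bounds and (4.1) also show that $v_N\le CA^{2\lambda}$ for $0\le H\le A/2$ and all $t\le1$.

Suppose (4.2) fails, and let $t<1$ be the largest time at which it does. At this time $v_N\le\Psi$ on $[-A/2,A/2]$, with equality at some $H\ge0$. At that point $\Psi_3\le v_N\le CA^{2\lambda}$, so $H\le A/3$. Therefore, at $(t,H)$,
$$m_N=\mu+\partial_H\Psi,\qquad-\partial_t\Psi\le-\partial_t^+v_N=\tfrac12(m_N^2-\mu^2)+\tfrac12V,\tag{4.3}$$
where $V=\mathbb E\langle(\bar\sigma_{\ell(t)}-m_N)^2\rangle_{t,H}$.

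Write $\partial_H\Psi=p-z$, where $z=2e^{-H/\rho}\le2$ and $p=\partial_H\Psi_2+\partial_H\Psi_3$. Then $|p|\le3s+\Psi_3$. Since $m_N\ge0$, we have $z-p\le\mu$, and so $(z-p)^2\le\mu z+z|p|+p^2$. It follows that
$$\tfrac12(m_N^2-\mu^2)\le-z/3+\mu\,\partial_H\Psi_2+CA^{2\lambda}\Psi_3+Cs^2.\tag{4.4}$$

To bound $V$, take $\eta=c_1\rho$ with a small constant $c_1$, and let $S$ be as in Lemma 4.1(c). Subtract from $v_N$ and $\Psi$ their common tangent at $H$. This gives convex functions $0\le\tilde v\le\tilde\Psi$ of the displacement from $H$, and
$$\tilde v'(2\eta)\le\tilde\Psi(3\eta)/\eta\le3\tilde\Psi'(3\eta).$$
The same argument applies on the left of $H$. Thus
$$S\le3\big[\partial_H\Psi(t,H+3\eta)-\partial_H\Psi(t,H-3\eta)\big]\le C(c_1z+s+\Psi_3).$$
Since $t\ge w^2$, we have $\nu_{\ell(t)}/\eta\le Cw^{1-3b}/c_1$. Also $S^{1-\lambda}\le s^{-\lambda}(S+s)$. Choosing first $c_1$ and then $w_+$ small, Lemma 4.1(c) gives
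$$V\le2S^2+w^{2-7b}(S+s)\le z/20+CA^{2\lambda}\Psi_3+Cw^{2-7b}s.\tag{4.5}$$

On the other hand, $\partial_t\Psi_1=\rho'(1+H/\rho)z$ with $0<\rho'\le2/A$. This is at most $z/10$ if $H/\rho\le A/40$, and at most $s^2$ otherwise. Hence
$$-\partial_t\Psi\ge-z/10-s^2+\mu\,\partial_H\Psi_2+\sqrt A\,\Psi_3+w^{2-8b}s .$$
This contradicts (4.3)–(4.5), and (4.2) is proved.

*Step 4: (G2).* We now know that $0\le v(t_*,\cdot)\le\Psi(t_*,\cdot)$ on $[-A/2,A/2]$. Consider the interval
$$\tfrac14w^{1.1b}t_*\le H\le3w^{-1.1b}t_* .$$
On it $H/\rho\ge A/4$, so $\Psi_1+\Psi_3\le w^{10}$. Moreover $|y|\le Cw^{-1.1b}t_*$, so
$$\Psi_2\le\frac{3sy^2}{2\omega}\le Cst_*w^{3.8b},\qquad\Psi_4\le st_*\big(2w^{1/9-6b}+w^{1/8-14b}\big)\le st_*w^{3.8b}.$$
Thus $0\le v\le Cst_*w^{3.8b}$ on this interval. By convexity,
$$|m(t_*,H)-\mu|\le Csw^{2.7b}\qquad\text{for }\tfrac12w^{1.1b}t_*\le H\le2w^{-1.1b}t_* .$$
The new parameter is $w'=wt_*^\kappa/\mu\ge w^{1.1}$, so this range contains the one required in (G2). Finally, $6\kappa\le b$ gives $\mu w'^3\ge\frac12sw^{6\kappa}\ge Csw^{2.7b}$. ∎

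## 5 Probabilistic estimates

We return to the original units, work on the circle, and omit the fixed time $t$ from the notation.

### 5.1 Fluctuations of block spins

Since $\langle\sigma_0\rangle_H\ge\tanh\beta(H+h_0-\bar t)$ and $T\le1$, there is a constant $C_0\ge\bar t$ such that $m_N(H_*)\ge\frac12$ for $H_*=C_0\max(1,\theta)$.

**Lemma 5.1.** *Let $|I|=r$, $0<\eta\le H_*$, and $d_x=\langle\sigma_x\rangle_{H+2\eta}-\langle\sigma_x\rangle_H$. Then*
$$\mathbb E\big\langle(\bar\sigma_I-m_N(H+2\eta))_+^2\big\rangle_H\le\frac{C\theta^2}{\eta^2r}\Big(\mathbb Ed_0+\sum_{|y|<r}\Gamma(y)\,\mathbb Ed_0d_y\Big).\tag{5.1}$$

**Proof.** Put
$$X=\frac1\eta\int_{H+\eta}^{H+2\eta}\langle\bar\sigma_I\rangle_u\,du,\qquad K_{xy}=\frac\beta\eta\int_{H+\eta}^{H+2\eta}\langle\sigma_x;\sigma_y\rangle_u\,du .$$
The matrix $K$ is symmetric with nonnegative entries, and $\sum_yK_{xy}\le d_x/\eta$. The Gaussian Poincaré inequality gives
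$$\operatorname{Var}X\le\frac{\theta^2}{r^2}\sum_{x,x'\in I}\sum_{y,y'}\Gamma(y-y')\,\mathbb EK_{xy}K_{x'y'}.$$
Let $B=\theta^2\eta^{-2}r^{-1}\sum_{|y|<r}\Gamma(y)\mathbb Ed_0d_y$. The terms with $|y-y'|\ge r$ contribute at most $\theta^2\eta^{-2}\Gamma(r)\mathbb E\bar d_I^{\,2}\le B$. For the other terms, average over the $N$ rotations of $I$. Each pair $x,x'$ lies in at most $r$ of them, and summing over $x,x'$ again gives at most $B$. So $\operatorname{Var}X\le2B$.

For $u\in[H,H+\eta]$ we have $\langle\bar\sigma_I\rangle_u\le X$, and $\mathbb EX\le m_N(H+2\eta)$. By stochastic monotonicity, the left side of (5.1) is at most
$$2\,\mathbb E\langle\bar\sigma_I;\bar\sigma_I\rangle_u+2\operatorname{Var}X .$$
The average of $\mathbb E\langle\bar\sigma_I;\bar\sigma_I\rangle_u$ over these $u$ is at most $T\,\mathbb Ed_0/(r\eta)$. Finally, $T\eta\le C_0\theta^2$ on $\mathcal D$. ∎

**Proof of Lemma 4.1.** In case (I) we have $M\ge m_0>0$. Then (a) is trivial, and (b) follows from $\bar\Delta_I\le2$ and $\mathbf E\bar\Delta_I\le2M$. The bracket in (5.1) is at most $3\mathbb Ed_0$, so (c) follows from (5.1) and its image under spin reversal.

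Consider case (C). Covering $\{|y|<2k\}$ by five arcs of length $k$ shows that $\sum_{|y|<2k}\mathbb Ed_0d_y\le5k\,\mathbb E\bar d_k^{\,2}$. So the right side of (5.1) is at most
$$C(\nu_r/\eta)^2\Big(r^{2\zeta-1}\mathbb Ed_0+\sum_k(k/r)^{1-2\zeta}\,\mathbb E\bar d_k^{\,2}\Big),\tag{5.2}$$
where $k$ runs over the powers of $2$ in $[1,r]$.

Let $\tilde m(H)=M\max(1,H/H_0)^\lambda$ and $q(r,H)=\mathbb E\langle(\bar\sigma_r)_+^2\rangle_H$. Take $\eta=H>0$. Monotonicity and symmetry give $\mathbb E\bar d_k^{\,2}\le4q(k,3H)$ and $\mathbb Ed_0\le2\le4q(1,3H)$. Therefore
$$\mathbb E\big\langle(\bar\sigma_r-3\tilde m(H))_+^2\big\rangle_H\le C(\nu_r/H)^2\sum_k(k/r)^{1-2\zeta}q(k,3H).\tag{5.3}$$
This also holds for $H>H_*$, where the left side vanishes.

For $L\ge1$, let $Q$ be the supremum of $q(r,H)/\tilde m(H)^2$ over all $r$ and all $H\ge L\nu_r$. It is finite. For such $r$ and $H$, and $k\le r$,
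$$q(k,3H)\le q\big(k,3H(r/k)^\zeta\big)\le9Q\,(r/k)^\lambda\,\tilde m(H)^2 .$$
Since $1-2\zeta\ge2\lambda$, the right side of (5.3) is at most $CQ(\nu_r/H)^2\tilde m(H)^2$. Hence $Q\le18+CQ/L^2$. Fixing $L$ large gives $Q\le36$.

Put $\hat H=\max(H_0,L\nu_r)$ and $\hat M=\tilde m(\hat H)$, so that $\hat M^2\le CM^2\Lambda_r$. Use (5.3) at $H=u\hat H$ with $u\ge1$. By monotonicity and symmetry, for $|g|\le H_0$,
$$\mathbb E\big\langle(|\bar\sigma_I|-3u^\lambda\hat M)_+^2\big\rangle_g\le Cu^{2\lambda-2}\hat M^2.\tag{5.4}$$
The choice $u=1$ proves (a).

For (b), put $x=3u^\lambda\hat M$ and $E=\sum_{i=1,2}(|\bar\sigma^i_I|-x)_+$. Then $\bar\Delta_I\le2x+E$, which implies $\bar\Delta_I^2\le4x\bar\Delta_I+4E^2$. We may assume $\mathbf E\bar\Delta_I>0$, and we take $u=2\hat M/\mathbf E\bar\Delta_I\ge1$. Then (5.4) gives $\mathbf E\bar\Delta_I^2\le C\hat M^{1+\lambda}(\mathbf E\bar\Delta_I)^{1-\lambda}$, which proves (b).

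For (c), note that $d$ is the mean of $\Delta$ given $h$, and that $\Lambda_k\le(r/k)^\lambda\Lambda_r$. So (b) gives
$$\mathbb E\bar d_k^{\,2}\le CM^2(r/k)^\lambda\Lambda_r(S/M)^{1-\lambda}.$$
The bound for $k=1$ also holds for $\mathbb Ed_0=\frac12\mathbf E\Delta_0^2$. Insert these bounds in (5.2), and treat the lower deviation by spin reversal. ∎

### 5.2 Localization and Gaussian shifts

Fix an arc $I$ of length $R$, and write $Y(g)=\langle\bar\sigma_I\rangle_g$.

**Lemma 5.2.** *Let $g^1\le g^2$ and $\eta>0$. Suppose that $g^3\ge g^1$ everywhere and $g^3\ge g^2+\eta$ on $I$. There is a monotone coupling for $g^1,g^2$ such that*
$$\mathbb EY(g^2)\le\mathbb EY(g^3)+\frac2\eta\sum_{2\le r\le\min(\ell(t),N/2)}a_r\min(r/R,1)\sqrt{q_r\,q_{\min(r,R)}}.\tag{5.5}$$
*Here $q_r$ is the maximum of $\mathbf E\bar\Delta_{I'}^2$ over arcs $I'$ of length $r$, and $\ell(0)=\infty$.*

**Proof.** Couple the two marginals outside $I$ monotonically, obtaining $\xi^1\le\xi^2$. Then couple the conditional laws inside $I$ monotonically. Given $\xi^1,\xi^2$, let $u^1,u^2,u^3$ be the vectors of magnetizations in $I$ for the following fields and boundary conditions, respectively:
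$$(g^1,\xi^1),\qquad(g^2,\xi^2),\qquad(g^2+\eta,\xi^1).$$
Put $F_x=\sum_{y\notin I}J_t(x,y)\Delta_y\ge0$. The free energy in $I$ is convex in the field, so $\sum_{x\in I}(F_x-\eta)(u_x^2-u_x^3)\ge0$. Since $u^3\ge u^1$, we obtain
$$\eta\sum_{x\in I}(u_x^2-u_x^3)\le\sum_{x\in I}F_x(u_x^2-u_x^1).$$
By FKG, the average of $\bar u^3_I$ over $\xi^1$ is at most $Y(g^3)$. Hence
$$\mathbb EY(g^2)-\mathbb EY(g^3)\le\frac1{\eta R}\,\mathbf E\sum_{x\in I,\,y\notin I}J_t(x,y)\Delta_x\Delta_y .$$
Now decompose $J_t$ into arcs $I'$ of length $r$, each of weight at most $a_r$. At most $2r$ of them meet both $I$ and its complement. Each contributes at most $\bar\Delta_{I'}^2$ if $r\le R$, and at most $(R/r)\bar\Delta_I\bar\Delta_{I'}$ if $r>R$. The Cauchy–Schwarz inequality gives (5.5). ∎

Under the assumptions of Lemma 4.1, with $|g^1|,|g^2|\le H_0$, we have $q_r\le CM^2\Lambda_r$. Then (5.5) yields
$$\mathbb EY(g^2)\le\mathbb EY(g^3)+CM^2\Lambda_RR^{-\gamma}/\eta.\tag{5.6}$$

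Next, let $D=\sum_{n=0}^{R-1}\Gamma(n)\ge R^{1-2\zeta}$, and define
$$\phi(y)=D^{-1}\sum_{x\in I}\Gamma(x-y),\qquad W=\frac1{\theta^2D}\sum_{x\in I}h_x .$$
Then $0\le\phi\le2$, $\phi\ge1$ on $I$, and $\operatorname{Var}W\le2/\nu_R^2$. For a function $F$ of $h$, the Cameron–Martin formula reads
$$G(u):=\mathbb EF(h+u\phi)=e^{-u^2\operatorname{Var}W/2}\,\mathbb E\big[Fe^{uW}\big].$$
The Cauchy–Schwarz inequality gives
$$G(u)^2\le e^{2u^2/\nu_R^2}\,\mathbb EF^2,\qquad G'(0)^2\le2\nu_R^{-2}\,\mathbb EF^2,\tag{5.7}$$
and, when $F\ge0$,
$$G(u)^2\le e^{2u'^2/\nu_R^2}\,G(u-u')\,G(u+u').\tag{5.8}$$

### 5.3 Proof of Lemma 4.2

We use the units of Section 4, at time $t=1$, and write $\ell=\ell(1)$. For large $N$, $m_N$ is $(18,2)$-bounded and $|m_N-1|\le2s$ on $[\frac12,2]$. Take $R=\lceil w^{-3/2}\rceil\ell$, so that $cw^{7/4}\le\nu_R\le Cw$. Apply Lemma 5.2 with
$$g^1=1-2\omega,\qquad g^2=1+2\omega,\qquad\eta=\omega,\qquad g^3=g^1+5\omega\phi .$$

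First let $F=Y(g^3)-Y(g^1)\ge0$ and $n=\lfloor\nu_R/5\omega\rfloor\ge cw^{-1/8}$. By (5.8),
$$G(0)\le C\big[G(5\omega j)+G(-5\omega j)\big]\qquad\text{for }1\le j\le n .$$
The sum of $G(5\omega j)$ over $|j|\le n$ telescopes. It is at most $m_N(1+C\nu_R)-m_N(1-C\nu_R)\le4s$. Hence $G(0)\le Cw^{1/8}s$.

Next let $r\le\ell$. Then $\nu_r^2\le Cw^2\ell/r$ and $\Lambda_r\le C(\ell/r)^\lambda$. We bound $q_r$ in two ways: by Lemma 4.1(b), and by Lemma 4.1(c) with $\eta=\frac18$ at both $g^1$ and $g^2$. This gives
$$q_r\le Cs^{1-\lambda}(\ell/r)^\lambda\min(1,w^2\ell/r)\le Cs^{1-\lambda}w^{1/2}(\ell/r)^{1/4+\lambda}.$$
We have $\gamma+\frac14+\lambda<1$, and $\ell^{-\gamma}$ is of order one in units of $\tau$. So the last term of (5.5) is at most
$$Cs^{1-\lambda}w^{1/2}\,\frac{\ell}{R\,\omega}\le Cs^{1-\lambda}w^{1/8}.$$
Altogether $m_N(1+2\omega)-m_N(1-2\omega)\le Cw^{1/8-3\lambda}s\le w^{1/9}s$. Let $N\to\infty$. ∎

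### 5.4 Proof of Proposition 3.3

Here $t=0$. Let $\epsilon=10^{-3}$. We first show that, if $M\ge m_0$,
$$m(\epsilon H_0/2)\le(1-p)M,\tag{5.9}$$
where $p\in(0,\frac12]$ depends on $w_1$ but not on $\kappa$.

Take $R=L\,\ell(H_0/M)$ with a large integer constant $L$. Measure magnetizations in units of $M$ and fields in units of $H_0$. Then $cw_1L^{-1/2}\le\nu_R\le C$. For large $N$, $m_N$ is $(3,1)$-bounded, and the error in (5.6) is at most $CL^{-\gamma}/\eta$.

For $0\le u\le\frac18$, the increasing function $f(u)=\mathbb EY(-\epsilon+u\phi)$ lies in $[-3,3]$. So one of the points $u=3\epsilon j$, $0\le j<40$, satisfies $f(u+3\epsilon)-f(u)\le6/40$. Fix this $u$. Apply (5.6) with $g^1=-\epsilon+u\phi$, $g^2=\epsilon+u\phi$, $\eta=\epsilon$ and $g^3=g^1+3\epsilon\phi$. For $L$ large,
$$\mathbb EY(\epsilon+u\phi)-\mathbb EY(-\epsilon+u\phi)\le\tfrac12 .$$

Now let
$$F=\big[Y(\tfrac12)-Y(-\tfrac12)\big]-\big[Y(\epsilon)-Y(-\epsilon)\big]\ge0 .$$
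Since $0\le u\phi\le\frac14$, monotonicity gives $G(u)\ge2m_N(\epsilon)-\frac12$ and $G(2u)\le6$. If $m_N(\epsilon)\ge\frac12$, then (5.8) with $u'=u$ gives
$$2\big[m_N(\tfrac12)-m_N(\epsilon)\big]=G(0)\ge\tfrac1{24}\,e^{-2u^2/\nu_R^2}\ge2p$$
for a suitable $p$. Thus $m_N(\epsilon)\le\max(\frac12,\,m_N(\frac12)-p)$ in all cases. Since $m(\frac12)\le1$, (2.4) gives (5.9).

Return to the original units. Put $\chi=(\epsilon/2)^2$, and choose $\kappa_1$ so that $\chi^{1/\delta}\ge1-p$ for $\kappa\le\kappa_1$. We claim that $m$ is $(\chi^{1/\delta}M,\chi H_0)$-bounded. For $H\le\sqrt\chi H_0$ this follows from (5.9). For larger $H$ it follows from the original bound, because $1/\delta\le\lambda/2$.

The new pair has the same value of $\theta H_0^\kappa M^{-1-\kappa}$ and a smaller value of $H_0/M$. We can therefore iterate for as long as its first entry is at least $m_0$. For $H\le H_0$ we obtain
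$$m(H)\le\max\big(m_0,\,2M(H/H_0)^{1/\delta}\big)\le\max\big(m_0,\,2\Theta(H)/w_1\big).\qquad∎$$

### 5.5 Proof of (2.2)

Fix a critical point in case (C), and take $t=0$. Constants may now depend on this point and on $\zeta$, but not on $L$ or $N$.

Put $H_0=KL^{-\zeta}$, with $K\ge\theta$ to be chosen and $L$ so large that $H_0\le1$. By (2.1), $m$ is $(M,H_0)$-bounded with $M=CH_0^{1/\delta}$. For large $N$, Lemma 4.1(a) gives
$$\mathbb E\langle\bar\sigma_R^2\rangle_0\le CM^2\qquad\text{for }L\le R\le N/2.\tag{5.10}$$

Take $|I|=L$ and $f(u)=\mathbb EY(u\phi)$, so that $f(0)=0$. Apply (5.6) with $g^1=0$, $g^2=\eta=H_0/8$ and $g^3=H_0\phi/4$. By (2.1),
$$f(H_0/4)\ge m_N(H_0/8)-CM^2L^{-\gamma}/H_0\ge\big(c-CK^{1/\delta-1}\big)M .$$
Fix $K$ so large that $f(H_0/4)\ge cM$. Now $H_0\asymp\nu_L$ and $M\asymp L^{-(\zeta-\gamma)}$. By (5.7), $\mathbb E[\langle\bar\sigma_L\rangle_0^2]\ge cM^2$. With (5.10) and Jensen's inequality, this proves the first part of (2.2) on the circle.

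Let $X(R)=\sum_{|x|\le R}\mathbb E\langle\sigma_0;\sigma_x\rangle_0$. For an arc $I$ of length $R$,
$$\frac d{du}\,\mathbb EY(u\phi)=\beta\sum_y\phi(y)\,\mathbb E\langle\bar\sigma_I;\sigma_y\rangle_{u\phi},\tag{5.11}$$
and $\phi\ge c$ within distance $R$ of $I$. So (5.7) and (5.10) give $X(R)\le CMR^\zeta$ for $L\le R\le N/2$, and hence for all $R\ge L$. In particular
$$X(2^jL)\le C\,2^{j\zeta}L^\gamma\qquad\text{for all }j\ge0.\tag{5.12}$$

For the lower bound take $R=L$. The right side of (5.11) is the mean of a nonnegative function of $h+u\phi$. Hence (5.8) gives $f'(u)^2\le Cf'(0)f'(2u)$ for $0\le u\le H_0/4$. Integrating and using Cauchy–Schwarz,
$$cM^2\le f(H_0/4)^2\le Cf'(0)\,H_0\,f(H_0/2)\le Cf'(0)\,H_0M .$$
Thus $f'(0)\ge cM/H_0\ge cL^\gamma$. On the other hand, the decay of $\phi$ gives
$$f'(0)\le C\sum_{j\ge0}2^{-2j\zeta}X(2^jL).$$
By (5.12), the terms with $j$ larger than some constant $j_0$ account for at most half of the lower bound. Therefore $X(2^{j_0}L)\ge cL^\gamma$. Since $X$ is increasing, this proves the second part of (2.2) on the circle.

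It remains to let $N\to\infty$. The law of $h$ on a fixed interval is the same on a large circle as on $\mathbb Z$. The Gibbs measure on that interval lies between those with plus and minus boundary conditions, up to errors in the couplings which vanish as $N\to\infty$. Since the infinite volume state is almost surely unique, the local quantities in (2.2) converge to their values in that state. This completes the proof of Theorem 2.1. ∎
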